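\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[2]{\smallskip\noindent$\bullet$~\textsc{Step #1. }\textit{#2. }}
\newcommand{\pf}{\noindent{\sl Proof.~}}
\newcommand{\qed}{\hfill$\square$\medskip}

\begin{document}
\title{\textbf{Focusing Extinction and Anomalous Self-Similarity\\ for Fractional Very Fast Diffusion Equations}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

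\begin{abstract}
We determine how radially nonincreasing solutions of $\partial_tu+(-\Delta)^s(u^m)=0$ in $\RR^d$ vanish, for all $0<s<1$ and all $0<m<(d-2s)/d$. There is exactly one similarity exponent for which a self-similar solution with a radially nonincreasing integrable profile exists. The profile is unique up to scaling, and it attracts in uniform relative error every radially nonincreasing solution with datum in the critical Lebesgue space. The main case is the Sobolev supercritical range $m<(d-2s)/(d+2s)$, where the solution focuses at one point as it vanishes. Phase-plane analysis and Sturm's theorem are not available for $s<1$. We replace them by an intersection principle for the averages of the Riesz potential with respect to the equilibrium measures of balls.
\end{abstract}

\tableofcontents

\section{Introduction}

We study the extinction of nonnegative solutions of
\begin{equation}\label{eq}
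\partial_tu+(-\Delta)^s(u^m)=0\quad\mbox{in }\RR^d\times(0,T),\qquad u(\cdot,0)=u_0,
\end{equation}
where $0<s<1$, $d>2s$, and $m$ is in the very fast diffusion range $0<m<m_c:=(d-2s)/d$. The basic theory is due to de Pablo, Quir\'os, Rodr\'iguez and V\'azquez \cite{DPQRV}; see \cite{VV,BPQ} for Marcinkiewicz and Lebesgue data. If $u_0\in L^{p_c}(\RR^d)$, $p_c=d(1-m)/2s$, the solution vanishes at a finite time $T$. Bonforte and V\'azquez \cite{BV} bounded $T$ from both sides and proved quantitative positivity estimates. These estimates do not tell at what rate, or with what shape, the solution vanishes. Since mass is not conserved, the answer cannot be guessed by dimensional analysis.

For $s=1$ the answer is classical. King \cite{King} found self-similar solutions of the second kind, whose anomalous exponent solves a nonlinear eigenvalue problem. Peletier and Zhang \cite{PZ} proved their existence and uniqueness by ODE methods, and Galaktionov and Peletier \cite{GP} proved that they attract radial solutions; see also \cite[Chapter 7]{VazLN}. For $s<1$ the profile equation is not an ODE, and the number of intersections of two radial solutions is not controlled by Sturm's theorem. The closest result we know is that of Jin and Xiong \cite{JX}, who extended a theorem of del Pino and S\'aez \cite{dPS}. It concerns the single exponent
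\[
m_s:=\frac{d-2s}{d+2s},
\]
for which the equation is conformally invariant and the profile is explicit.

\medskip
\noindent\textbf{Outline of the paper and main results.}
The exponent $m_s$ divides the very fast range in two. Our main interest is the {\sl focusing range} $0<m<m_s$, but the proof does not distinguish between the two sides.

\begin{thm}[Extinction profile]\label{main}
Let $0<s<1$, $d>2s$ and $0<m<m_c$. There are a number $\beta=\beta(m,s,d)$ and a smooth, positive, radially nonincreasing function $F$, with $F(0)=1$ and $\lim_{|x|\to\infty}|x|^{(d-2s)/m}F(x)\in(0,\infty)$, with the following properties. Put
\begin{equation}\label{ss}
U_\lambda(x,S)=\lambda^{\frac{2s}{1-m}}S^\alpha F(\lambda S^\beta x),\qquad \alpha=\frac{1+2s\beta}{1-m},\qquad \lambda,S>0.
\end{equation}
\begin{itemize}
\item[(i)] Each $U_\lambda(x,T-t)$ solves the equation. If $0\le u_0\in L^{p_c}(\RR^d)$ is radially nonincreasing, $u_0\not\equiv0$, and $T$ is the extinction time of its solution $u$, there is $\lambda>0$ such that
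\[
\lim_{t\uparrow T}\ \sup_{x\in\RR^d}\left|\frac{u(x,t)}{U_\lambda(x,T-t)}-1\right|=0 .
\]
\item[(ii)] Every solution $(T-t)^{\alpha'}F_1((T-t)^{\beta'}x)$ that vanishes at time $T$, with $0\le F_1\in L^{p_c}(\RR^d)$ radially nonincreasing and nontrivial, is one of the $U_\lambda(x,T-t)$.
\item[(iii)] The exponent $\beta$ depends continuously on $m$, has the sign of $m-m_s$, and satisfies
\[
-\frac1{2-2m(1-s)}\le\beta<\frac1{d(1-m)-2s}.
\]
\end{itemize}
\end{thm}

In particular $\|u(t)\|_{q}\sim C_q(T-t)^{\alpha-d\beta/q}$ for all $1\le q\le\infty$. In the focusing range the mass concentrates at the origin, on the scale $(T-t)^{|\beta|}$. The solution then vanishes at two different rates: like $(T-t)^\alpha$ at $x=0$, and like $(T-t)^{\alpha+|\beta|(d-2s)/m}$ at every other point. We do not treat data that are not radially nonincreasing, and we do not obtain a rate of convergence.

Section \ref{s2} collects basic estimates. Section \ref{s3} contains the main tool, Theorem \ref{sturm}: if the averaged potential of a solution crosses those of a reference solution, at all its time levels, in one direction only, it keeps doing so. Section \ref{s4} gives a strict version, valid up to $|x|=\infty$. In Section \ref{s5} we deduce that every ancient solution with the expected two-sided bounds is self-similar, and that it attracts all other solutions. In Section \ref{s6} we prove uniform bounds for the profiles, and construct them by continuation in $m$ from $m=m_s$. Technical complements are in the Appendix.

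\medskip
\noindent{\sc About the method.}
Ordering solutions by steepness goes back to the work of Kolmogorov, Petrovskii and Piskunov on fronts. The optimization of a symmetry parameter in Section \ref{s5} is the sliding method \cite{BN}, and the overall scheme follows the theory of bistable fronts \cite{FM,Chen}. Potentials were used for \eqref{eq} in \cite{Vaz,BV2}. The factorization \eqref{fact} is a form of the classical expression of radial Riesz potentials through one-dimensional fractional integrals \cite{SKM}. Oscillation bounds for eigenfunctions of fractional Schr\"odinger operators were proved in \cite{FLS} by a different method. To our knowledge the parabolic intersection principle below is new.

\medskip
\noindent{\sc Notations.}
We write $L=(-\Delta)^s$, $I=L^{-1}$ for the Riesz potential, $r=|x|$, $\jb{x}=(1+r^2)^{1/2}$, and
\[
\nu=d-2s,\qquad p=\frac1m,\qquad \gamma=\frac{2sm}{1-m}=\frac{2s}{p-1},\qquad \delta=\nu p-d .
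\]
The condition $m<m_c$ means $\delta>0$, or equivalently $\gamma<\nu$. For a solution $u$ we put $v=u^m$ and $P=Iu$. We write $f\approx g$ if $f/g$ lies between two positive constants. Except in the proof of Lemma \ref{tail}, all solutions are radially nonincreasing.

\section{Basic estimates in the very fast diffusion range}\label{s2}

We use the following known facts. For $0\le u_0\in L^1\cap L^\infty$ there is a unique bounded weak solution. Comparison and $L^1$ contraction hold, and $t^{-1/(1-m)}u$ is nonincreasing in $t$ \cite{DPQRV}. The extinction time satisfies $T\le C\|u_0\|_{p_c}^{1-m}$ \cite[Proposition 5.3]{BV}. Radial monotonicity is preserved, by the reflection principle \cite{Vaz}. Positive bounded solutions are classical \cite{VPQR}. For $u_0\in L^{p_c}$, the solution means the minimal one of \cite[Section 3]{BV}, that is, the increasing limit of the solutions $u_n$ with data $u_{0,n}=\min(u_0,n)\chi_{B_n}$.

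For a bounded integrable solution, $P(t)-P(t')+\int_{t'}^tv$ is bounded, $s$-harmonic and in $L^p$, so it vanishes. Thus $P_t=-v=-(LP)^m$. The time monotonicity then gives, for $0<t'<t<t''$,
\begin{equation}\label{bc}
\Big(\frac t{t''}\Big)^{\frac m{1-m}}\frac{P(t)-P(t'')}{t''-t}\le v(t)\le\Big(\frac t{t'}\Big)^{\frac m{1-m}}\frac{P(t')-P(t)}{t-t'} .
\end{equation}
Let $u,\tilde u\le K$ be solutions with exponents $m,\tilde m$. At a maximum point of $P-\tilde P$ we have $u\ge\tilde u$, and at a minimum point $u\le\tilde u$. Hence
\begin{equation}\label{mp}
\|P(t)-\tilde P(t)\|_\infty\le\|P(t_0)-\tilde P(t_0)\|_\infty+(t-t_0)\max_{0\le y\le K}|y^m-y^{\tilde m}| .
\end{equation}

\begin{lem}[Tail behaviour]\label{tail}
Let $0\le u_0\in L^{p_c}$, $u_0\not\equiv0$. On compact subintervals of $(0,T)$,
\begin{equation}\label{twoside}
u\approx\jb x^{-\nu p},\qquad |\nabla^ju|\le C_j\jb x^{-j}u\quad(j\ge1).
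\end{equation}
\end{lem}
\pf Fix $t>0$. Choose $j$ so large that the solutions with data $u_{0,n}-u_{0,j}$, $n\ge j$, vanish before $t/2$. By comparison, $\int_0^{t/2}v_n\ge I(u_{0,n}-u_{0,j})$. So $P_n(t/2)\le Iu_{0,j}\le C\jb x^{-\nu}$, and \eqref{bc} gives $u_n\le C\jb x^{-\nu p}$ from time $t$ on. As $\nu p>d$, the limit $u$ is a bounded weak solution for positive times.

For $t<T$ we have $P(t)\ge c\jb x^{-\nu}$, and \eqref{bc} with $t''=T$ gives the lower bound. The derivative bounds follow from Proposition \ref{reg}, rescaled to balls of radius $\jb x/4$ and time intervals of length $c\jb x^{-\delta}$. \qed

\begin{lem}[Shape and life time]\label{shape}
{\rm(a)} For $0<t<T$ we have $T-t\le C\big(\sup r^\gamma P(t)\big)^{1-m}$.

\noindent{\rm(b)} Let $T/2\le t_1<t_2<T$, and suppose that $P(t)\approx A(t)\jb{x/\ell(t)}^{-\nu}$ on $[t_1,t_2]$. Then $A\ell^\gamma\approx(T-t)^{1/(1-m)}$, and $\ell(t)\approx\ell(t')$ if $T-t\le T-t'\le2(T-t)$. Moreover, for $(t_1+T)/2\le t\le t_2$,
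\[
u(x,t)\approx(T-t)^{\frac1{1-m}}\ell(t)^{-\frac{2s}{1-m}}\jb{x/\ell(t)}^{-\nu p}.
\]
The constants depend only on those in the hypothesis and, locally uniformly, on $m$.
\end{lem}
\pf (a) Let $Z(t)=\max r^\gamma P$. At a maximum point, $u\ge ZL(r^{-\gamma})=cZr^{-\gamma p}$ with $c>0$, by \eqref{power}. Hence $Z'\le-(cZ)^m$ a.e., while $Z>0$ up to time $T$.

(b) By \eqref{bc}, $u\ge c(P/(T-t))^p$. Applying $I$ at the origin gives $A\ge cA^p\ell^{2s}(T-t)^{-p}$, that is, $A\ell^\gamma\le C(T-t)^{1/(1-m)}$. Part (a) gives the reverse bound. The inequality $P(t)\le P(t')$, read at $r=0$ and as $r\to\infty$, gives $\ell(t)\approx\ell(t')$. Finally use \eqref{bc} with $t'=2t-T$ and $t''=T$. \qed

If $u\le C\jb x^{-\nu p}$, then $r^\nu P\to c_0M$ as $r\to\infty$, where $M=\int u$ and $c_0$ is the constant of the Riesz kernel.

\begin{lem}[Compactness]\label{cpt}
Let $u_n$ be solutions with exponents $m_n\to m\in(0,m_c)$, on time intervals exhausting an interval $J$ which is open on the left. Assume $u_n\approx\jb x^{-\nu/m_n}$, uniformly on compact subintervals of $J$.

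\noindent{\rm(a)} A subsequence converges locally uniformly, with all spatial derivatives, to a solution $u$. Also $\jb x^\nu(P_n-P)\to0$ uniformly in $x$, locally uniformly in $t$.

\noindent{\rm(b)} If $J=(-\infty,0)$ and $M(t)=\int u(t)$ is differentiable at $t_0$, then $r_n^\nu v_n(r_n,t_n)\to c_0|M'(t_0)|$ whenever $r_n\to\infty$ and $t_n\to t_0$.
\end{lem}
\pf Proposition \ref{reg} gives the local convergence. Then $|u_n-u|\le o(1)\jb x^{-d-\delta/2}$, and we apply $I$. By \eqref{mp}, $u$ is the solution issued from any of its time slices. For (b), use \eqref{bc} with the origin of time tending to $-\infty$. It traps $r_n^\nu v_n(r_n,t_n)$ between quantities that converge to the forward and backward difference quotients of $-c_0M$ at $t_0$. \qed

We write $u_n\to u$ for convergence in the sense of this lemma.

\section{An intersection principle for averaged potentials}\label{s3}

Radial functions will also be viewed as functions of $z=r^2$. Smooth radial functions are smooth in $z\in[0,\infty)$. Define
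\[
\cA f(z)=c\int_0^1f(\theta z)\,\theta^{\frac d2-1}(1-\theta)^{-s}\,d\theta,\qquad \cA1=1 .
\]
This is the mean of $f$ with respect to the equilibrium measure of the ball $B_r$. The {\sl averaged potential} of $u$ is $Q=\cA P$, and it satisfies $Q_t=-\cA v$. Let $\bar u$ be the usual mean of $u$ over $B_r$, so that $u=\bar u+\frac2dz\bar u_z$. Put
\[
\cJ f(z)=\int_0^\infty f(z+y)\,y^{s-1}dy,\qquad Df(z)=\int_0^\infty\big(f(z)-f(z+y)\big)\,y^{-1-s}dy .
\]
We check in the Appendix that, with positive constants $c_1,c_2$,
\begin{equation}\label{fact}
Q=c_1\cJ\bar u,\qquad u=\cB Q:=c_2\Big(1+\frac2dz\partial_z\Big)DQ,\qquad Y:=\nu Q+2zQ_z=c_1d\,\cJ u .
\end{equation}
So $Q$ is nonincreasing and $r^\nu Q$ is nondecreasing. Also
\[
P\le Q\approx\int u(y)\max(r,|y|)^{-\nu}dy\le CP,
\]
whence $Q\approx P$.

Under \eqref{twoside} we have $Y\approx\jb r^{-\nu-\delta}$ and $-Q_z\approx\jb r^{-\nu-2}$. For the lower bound on $-Q_z$, note that $-\bar u_z=d(\bar u-u)/2z$ is nonnegative, and is at least $cz^{-d/2-1}$ for large $z$. Consequently
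\begin{equation}\label{zeta}
-2zQ_z/Y\approx\zeta(r):=r^2\jb r^{\delta-2}.
\end{equation}

The next lemma is the reason for using $Q$. Since $\cB$ only looks outwards and $\cA$ only looks inwards, an increasing coefficient can be inserted between them without loss of sign.

\begin{lem}[Sign at a contact point]\label{sign}
Let $b>0$ be nondecreasing, and let $b,q$ be smooth on $(0,\infty)$. Assume that $q(z_0)=q'(z_0)=0$, and that $q$ is bounded and nonpositive on $[z_0,\infty)$. Put $\rho=\cA(b\,\cB q)$.
\begin{itemize}
\item[(i)] Let $z_0\ge0$, let $b,q$ be smooth up to $0$, $q'\le0$ on $[0,z_0]$, and $q\not\equiv0$. Then $(\rho/h)'(z_0)>0$ for every positive nonincreasing $C^1$ function $h$ such that $z^{d/2}h$ is nondecreasing.
\item[(ii)] Let $z_0>0$ and $q'\ge0$ on $(0,z_0]$. Suppose that $q+Cz^{-\theta/2}$ is smooth up to $0$ for some $C>0$ and $0<\theta<\nu$. Then $\rho(z_0)\ge0$.
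\end{itemize}
\end{lem}
\pf Assume first $z_0>0$. Write $q=q_1+q_2$ with $q_1=q\chi_{\{z<z_0\}}$, and let $\rho_i=\cA(b\,\cB q_i)$. In case (i) the sign conditions force $q''(z_0)=0$. So the $q_i$ are locally $C^{2,1}$, and $\cB q_i$ and $\rho_i$ are $C^1$. In case (ii) the $q_i$ are $C^{1,1}$ near $z_0$, and the $\rho_i$ are continuous there.

\step1{The outer part}
For $z<z_0$,
\[
Dq_2(z)=\int_{z_0}^\infty|q(y)|\,(y-z)^{-1-s}dy .
\]
This function and all its derivatives are nonnegative. Hence $b\,\cB q_2$ is nonnegative and nondecreasing on $(0,z_0)$, and $\rho_2(z_0)\ge0$. In case (i) we also get $\rho_2'(z_0)\ge0$, strictly if $q_2\not\equiv0$. Since $h'\le0$, the same holds for $(\rho_2/h)'(z_0)$.

\step2{The inner part}
Let $\cM=z^{d/2}Dq_1$. It vanishes for $z\ge z_0$ and tends to $0$ as $z\to0$. Also $z^{d/2-1}\cB q_1$ is a positive multiple of $\cM'$. For $z>z_0$, integration by parts gives
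\[
z^{d/2}\rho_1(z)=-c\int_0^{z_0}\cM(y)\left[b'(y)\Big(1-\frac yz\Big)^{-s}+s\,b(y)\,\frac{z^s}{(z-y)^{1+s}}\right]dy,\qquad c>0 .
\]
Both terms in the bracket are nonnegative and nonincreasing in $z$, and the second has strictly negative derivative.

In case (i), $q_1$ is nonincreasing, so $\cM\ge0$. Letting $z\downarrow z_0$, we find $z^{d/2}\rho_1\le0$ and $(z^{d/2}\rho_1)'\ge0$ at $z_0$, the latter strictly if $q_1\not\equiv0$. Dividing by the nondecreasing function $z^{d/2}h$ gives $(\rho_1/h)'(z_0)\ge0$, again strictly if $q_1\not\equiv0$. In case (ii), $\cM\le0$, so $\rho_1(z_0)\ge0$.

\step3{Contact at the origin}
If $z_0=0$, then $Dq(0)=\int_0^\infty|q|y^{-1-s}dy>0$ and $(Dq)'(0)=(1+s)\int_0^\infty|q|y^{-2-s}dy>0$. Hence $\rho(0)>0$ and $\rho'(0)>0$. \qed

\subsection{Reference solutions}

\begin{defn}\label{class}
The class $\cU=\cU_m$ consists of the radially nonincreasing solutions defined for all $t<0$, written as $U(x,S)$ with $S=-t$, such that for some function $\ell(S)>0$
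\begin{equation}\label{ghp}
U(x,S)\approx S^{\frac1{1-m}}\ell(S)^{-\frac{2s}{1-m}}\jb{x/\ell(S)}^{-\nu p}\qquad\mbox{for all }x\in\RR^d,\ S>0 .
\end{equation}
\end{defn}

The class, with its constants, is invariant under the scalings
\begin{equation}\label{scal}
U\mapsto k^{-\frac1{1-m}}\lambda^{\frac{2s}{1-m}}U(\lambda x,kS).
\end{equation}
We write $U_\lambda$ for the case $k=1$. For $U\in\cU$ let $V=U^m$, $\Pi=IU$, $\cQ=\cA\Pi$, $\cY=c_1d\,\cJ U$ and $h=\cQ_S=\cA V$.

By \eqref{ghp}, $S\Pi_S\approx\Pi$ and $S\cQ_S\approx\cQ$. Thus $\cQ(z,\cdot)$ increases from $0$ to $\infty$, between two powers of $S$, and so does the mass $M_U(S)$. In particular $U$ vanishes at $S=0$, and $\ell(S')\approx\ell(S)$ when $S'\approx S$. Estimates \eqref{twoside} and \eqref{zeta} hold uniformly in the variable $r/\ell(S)$.

Sending the initial time to $-\infty$ in the time monotonicity gives $U_S\ge0$. Therefore $\nu h+2zh_z=\cY_S\ge0$. Since $V$ is radially nonincreasing, we obtain
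\begin{equation}\label{h}
h_z\le0,\qquad (z^{d/2}h)_z\ge0 .
\end{equation}

The graphs of $\cQ(\cdot,S)$, $S>0$, foliate the quadrant $\{z\ge0,\ y>0\}$. Let $\Sigma(z,y)<0$ be the slope of the leaf through $(z,y)$. By \eqref{h}, $\Sigma$ is nonincreasing in $y$.

Given another solution $u$, define its {\sl level} $\sigma(z,t)$ by $\cQ(z,\sigma)=Q(z,t)$, and put
\[
\Theta[u(t),U](z)=\frac{Q_z(z,t)}{\cQ_z(z,\sigma)}\cdot\frac{\cY(z,\sigma)}{Y(z,t)} .
\]
The conditions $\Theta\ge1$, $Q_z\le\Sigma(z,Q)$ and $\sigma_z\le0$ are equivalent, and so are their strict versions. When they hold for all $z\ge0$ we write $u(t)\succ U$. It means that $Q(\cdot,t)$ can cross a leaf only downwards. We write $u(t)\prec U$ for the opposite inequalities. The quantity $\Theta$ is unchanged when the same scaling \eqref{scal} is applied to $u$ and $U$.

\begin{lem}[Motion of a contact point]\label{contact}
Let $\eta\in\RR$, and define $\sigma$ by $\cQ(z,\sigma)=Q+\eta$ on the set where $Q+\eta>0$. Suppose that at time $t_1$ we have $\sigma_z\le0$ on that set, and $\sigma_z(z_0,t_1)=0$. Then $\partial_t\sigma_z(z_0,t_1)<0$, unless $\eta=0$ and $\sigma(\cdot,t_1)$ is constant. If $\eta\ge0$, the statement also holds with both inequalities for $\sigma_z$ and $\partial_t\sigma_z$ reversed.
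\end{lem}
\pf Let $S_0=\sigma(z_0,t_1)$ and $q=Q(\cdot,t_1)+\eta-\cQ(\cdot,S_0)$. Then $q(z_0)=q'(z_0)=0$, and $q\le0$ on $[z_0,\infty)$. On $[0,z_0]$ we have $\sigma\ge S_0$, so
\[
q'=h(z,\sigma)\,\sigma_z+\int_{S_0}^\sigma h_z(z,S)\,dS\le0 .
\]
By \eqref{fact}, $\cB q=u-U$, where $U=U(\cdot,S_0)$. Hence $u^m-U^m=b\,\cB q$ with
\begin{equation}\label{b}
b=m\int_0^1\big(\theta u+(1-\theta)U\big)^{m-1}d\theta .
\end{equation}
This is nondecreasing in $z$, because $m<1$ and both $u$ and $U$ are nonincreasing.

Now $\sigma_t=-\cA v/h(z,\sigma)$, and $\cA v=h(\cdot,S_0)+\rho$ at time $t_1$. Since $\sigma_z(z_0,t_1)=0$, we get $\partial_t\sigma_z(z_0,t_1)=-(\rho/h(\cdot,S_0))'(z_0)$. This is negative by Lemma \ref{sign}(i) and \eqref{h}, unless $q\equiv0$. For the reversed statement apply the same argument to $-q$. \qed

\begin{thm}[Intersection principle]\label{sturm}
Let $U\in\cU$, and let $u$ be a solution satisfying \eqref{twoside} on compact subintervals of $[t_0,T)$. If $\Theta[u(t_0),U]>1$ on $[0,\infty)$, then $u(t)\succ U$ for all $t\in[t_0,T)$. If $\Theta[u(t_0),U]<1$ on $[0,\infty)$, then $u(t)\prec U$ for all such $t$.
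\end{thm}
\pf Fix $t_2<T$ and $0<\eta<Q(0,t_2)$. In the first case, put $\Sigma(z,y)=0$ for $y\le0$. The extension is continuous for $z>0$, since $2z|\Sigma|\le\nu y$ for $y>0$. We claim that
\[
Q_z<\Sigma(z,Q-\eta)\qquad\mbox{on }[0,\infty)\times[t_0,t_2].
\]
This is true at $t_0$, because $\Sigma$ is nonincreasing in $y$. It is true wherever $Q\le\eta$, in particular for large $z$, because $Q_z<0$. If the claim fails, there is a first time $t_1$ and a point $z_0$ at which equality holds. The level of $Q-\eta$ then has $\partial_t\sigma_z(z_0,t_1)\ge0$, contradicting Lemma \ref{contact}. Now let $\eta\to0$.

In the second case we prove in the same way that $Q_z>\Sigma(z,Q+\eta)$. Only large $z$ needs comment. We have $2z|Q_z|\le\nu Q\to0$ as $z\to\infty$. On the other hand, the level $S$ of the leaf through $(z,\eta)$ tends to infinity. So $\cQ(0,S)/\eta\to\infty$, and hence $r/\ell(S)\to\infty$. By \eqref{zeta}, $2z|\Sigma(z,Q+\eta)|\ge2z|\Sigma(z,\eta)|\to\nu\eta$. \qed

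The hypothesis can always be arranged by dilating the reference solution.

\begin{lem}[Initial ordering]\label{entry}
Let $U\in\cU$. Suppose that $Q(\cdot,t_0)\approx\cQ(\cdot,S_0)$ and $-2zQ_z/Y\approx\zeta(r/\ell(S_0))$ at time $t_0$. There is $\lambda_0>0$, depending only on the constants in these relations and in \eqref{ghp}, such that
\[
\Theta[u(t_0),U_\lambda]\ge2\quad\mbox{if }\lambda\le\lambda_0,\qquad \Theta[u(t_0),U_\lambda]\le1/2\quad\mbox{if }\lambda\ge1/\lambda_0 .
\]
\end{lem}
\pf By scaling let $S_0=\ell(S_0)=1$, so that $Q\approx\min(1,r^{-\nu})$. The leaf of $U_\lambda$ at level $S$ has length scale $l=\ell(S)/\lambda$. It is comparable to $\min(H_1,H_2r^{-\nu})$, where
\[
H_1=\lambda^\gamma\cQ(0,S),\qquad H_2=\lambda^{\gamma-\nu}M_U(S),\qquad H_2/H_1\approx l^\nu .
\]
At a point where this leaf meets the graph of $Q$, we have $\Theta\approx\zeta(r)/\zeta(r/l)$. This is uniformly large if $l$ is large, and uniformly small if $l$ is small.

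Fix $K>1$. If the leaf meets the graph and $l\le K$, then $H_1\ge c(K)$ and $H_2\le C(K)$. As $\lambda\to0$, the first bound forces $S\to\infty$ and the second forces $S\to0$. So $l>K$ for all such leaves when $\lambda$ is small. Similarly, $l\ge1/K$ implies $H_1\le C(K)$ and $H_2\ge c(K)$, which is impossible for large $\lambda$. \qed

\section{Strict comparison of ancient solutions}\label{s4}

To improve an ordering we need it to be strict uniformly up to $z=\infty$. This requires an argument of Hopf type at infinity.

\begin{prop}[Strict ordering]\label{strict}
Let $U,\tilde u\in\cU$ be different, and assume $\tilde u(t)\succ U$ for all $t<0$. Then there is $t_0<0$ with the following property. If $u_n\to\tilde u$ and $U_n\to U$ on $(-\infty,0)$, with $U_n\in\cU$, then
\[
\inf_{z\ge0}\Theta[u_n(t_0),U_n](z)>1\qquad\mbox{for all large }n.
\]
\end{prop}
\pf Let $\sigma$ be the level of $\tilde u$, and mark with a tilde the quantities associated with $\tilde u$.

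\step1{Finite points}
If $\sigma(\cdot,t)$ is constant, then $\tilde u(t)=U(\cdot,\sigma)$, and comparing life times gives $\sigma=-t$. As $\tilde u\ne U$, there is an interval $J$ on which $\sigma(\cdot,t)$ is never constant. Since $\sigma_z\le0$ at all times, $\partial_t\sigma_z$ vanishes at any zero of $\sigma_z$. By Lemma \ref{contact}, $\sigma_z<0$ on $[0,\infty)\times J$. So for $t_0\in J$ and $z_n\to z<\infty$ we have $\lim\Theta[u_n(t_0),U_n](z_n)>1$.

\step2{The point at infinity}
The limit $\sigma_\infty(t)=\sigma(\infty,t)$ is determined by $M_U(\sigma_\infty)=\tilde M(t)$. Both masses have derivatives bounded above and away from zero on compact intervals. Hence, for a.e.\ $t_0\in J$, $\tilde M$ is differentiable at $t_0$ and $M_U$ is differentiable at $\sigma_\infty(t_0)$.

Fix such a $t_0$ and let $z_n\to\infty$. The corresponding levels tend to $\sigma_\infty(t_0)$. The first factor in $\Theta$ tends to $1$, because $Y_n=o(Q_n)$ and $\cY_n=o(\cQ_n)$ there. The second is evaluated by \eqref{fact} and Lemma \ref{cpt}(b):
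\[
\Theta[u_n(t_0),U_n](z_n)\to\left(\frac{M_U'(\sigma_\infty(t_0))}{|\tilde M'(t_0)|}\right)^p=|\sigma_\infty'(t_0)|^{-p}.
\]
Taking constant sequences shows that this limit is at least $1$. If it exceeds $1$ for one such $t_0$, we are done. Otherwise $\sigma_\infty(t)=S_1-t$ on $J$ for a constant $S_1$. We show that this is impossible.

\step3{A difference with zero mass}
From now on $U$ stands for the solution $U(\cdot,S_1-t)$, and $\omega=\tilde u-U$. Then $\int\omega=0$ for $t\in J$, and so
\[
\cM(r,t):=\int_{B_r}\omega=O(r^{-\delta}).
\]
The function $q=\tilde Q-\cQ$ is strictly decreasing in $z$, by Step 1 and the formula for $q'$ in Lemma \ref{contact}. Since $\cM=c\,r^dDq$, we have $\cM>0$ for $r>0$.

Let $b=mU^{m-1}\approx\jb r^{2s+\delta}$, and fix $0<k<\min(\nu,\delta/2)$. Shrink $J$ to a small compact interval around a time chosen as in Step 2. By Lemma \ref{cpt}(b), $r^\nu V$ is then as close to a constant as we wish for large $r$. Interpolating with the bounds on second derivatives, $-rV_r/V$ is close to $\nu$. As $\nu(p-1)=2s+\delta$, there is $R_0\ge1$ with
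\[
rb_r/b\ge2s+2k\qquad\mbox{for }r\ge R_0,\ t\in J .
\]

\step4{A weighted integral that grows too fast}
For large $R$ let $\varphi_R=\jb{x/R}^{-2s-k}$, and
\[
E_R(t)=\int(\tilde P-\Pi)\varphi_R\,dx=\int_0^\infty\cM\,(-\partial_rI\varphi_R)\,dr .
\]
We have $0\le-\partial_rI\varphi_R\le Cw_R$, where $w_R=\min(rR^{2s-2},R^{2s+k}r^{-k-1})$. Thus $E_R\ge0$. The first expression gives $E_R\le CR^{2s}$.

By concavity, $\tilde v-V\le b\,\omega$. Therefore
\[
E_R'\ge-\int b\,\omega\,\varphi_R\,dx=\int_0^\infty\cM\,\partial_r(b\varphi_R)\,dr .
\]
There is no boundary term, since $b\varphi_R\cM=O(r^{-k})$.

Fix $0<\theta<\min(\delta,2-2s)$. For $r\ge R_0$,
\[
\partial_r(b\varphi_R)\ge kb\varphi_R/r\ge c\,r^{2s+\delta-1}\varphi_R\ge cR^\theta w_R .
\]
For $r\le R_0$ we have $\partial_r(b\varphi_R)\ge-CR^{-2}$, and this region contributes at most $CR^{2s-2}$ to $E_R$. Finally, the interval $(R_0,R_0+1)$ contributes at least $2c_*$ to the lower bound for $E_R'$, with $c_*>0$ independent of $R$ and $t\in J$. Using half of the integral over $r\ge R_0$ for each purpose, we obtain
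\[
E_R'\ge cR^\theta E_R+c_*-CR^{\theta+2s-2}-CR^{-2}\ge cR^\theta E_R+c_*/2\qquad\mbox{on }J
\]
for large $R$. At the end of $J$ this gives $E_R\ge cR^{-\theta}(e^{cR^\theta|J|}-1)$, which contradicts $E_R\le CR^{2s}$. \qed

\section{Self-similarity and behaviour near extinction}\label{s5}

\begin{thm}[Ancient solutions]\label{anc}
Every $U\in\cU$ has the form $U(x,S)=S^\alpha F(S^\beta x)$, with $\alpha=(1+2s\beta)/(1-m)$. Moreover, $N:=-r\cQ_r/\cQ$ is nondecreasing in $r$, from $0$ to $\nu$.
\end{thm}
\pf
\step1{Sliding}
Let $U,\tilde u\in\cU$ with $\tilde u(\cdot,-S)\approx U(\cdot,S)$ for all $S>0$. Put
\[
\Lambda=\{\lambda>0:\ \tilde u(t)\succ U_\lambda\mbox{ for all }t<0\}.
\]
This set is closed in $(0,\infty)$. By Lemma \ref{entry} it is bounded above and contains all small $\lambda$.

Take $k_n\to\infty$, and apply to both solutions the scaling \eqref{scal} with parameters $k_n$ and $\ell(k_n)$. Along a subsequence, the rescaled pairs converge to a pair $U^\infty,\tilde u^\infty\in\cU$. We claim that
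\begin{equation}\label{slide}
\tilde u^\infty=U^\infty_{\lambda_*}\quad\mbox{whenever $\lambda_*\in\Lambda$ is the limit of a decreasing sequence }\lambda_j\notin\Lambda .
\end{equation}
Indeed, $\tilde u^\infty(t)\succ U^\infty_{\lambda_*}$ for all $t$. If the two solutions were different, Proposition \ref{strict} would provide a time $t_0$. Let $t_j$ be a time at which $\tilde u(t_j)\succ U_{\lambda_j}$ fails, and choose $n_j\to\infty$ with $k_{n_j}t_0<t_j$. For large $j$ we get $\Theta[\tilde u(k_{n_j}t_0),U_{\lambda_j}]>1$. Theorem \ref{sturm} then gives $\tilde u(t_j)\succ U_{\lambda_j}$, a contradiction.

\step2{Comparable solutions are dilations of each other}
Let $\lambda_*=\max\Lambda$, and let $\mu_*$ be the corresponding number when the roles of $U$ and $\tilde u$ are exchanged. By \eqref{slide}, $\tilde u^\infty=U^\infty_{\lambda_*}$ and $U^\infty=\tilde u^\infty_{\mu_*}$. Evaluating at the origin gives $\lambda_*\mu_*=1$.

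So each of $\tilde u$ and $U_{\lambda_*}$ is steeper than the other, and their slope fields coincide. The level of $\tilde u$ with respect to $U_{\lambda_*}$ is therefore constant in $z$ at each time. Hence $\tilde u=U_{\lambda_*}$.

\step3{Self-similarity}
For $k>0$ the solution $k^{-1/(1-m)}U(x,kS)$ is comparable to $U$. By Step 2 it equals $U_{\lambda(k)}$. The value at the origin determines $\lambda(k)$, and shows that it is continuous and multiplicative. Thus $\lambda(k)=k^\beta$, and taking $S=1$ gives the stated form.

\step4{Monotonicity of $N$}
We now have $\cQ(r,S)=S^a\cQ(S^\beta r,1)$, so that
\begin{equation}\label{profile}
S\,\cA V=(a-\beta N)\,\cQ,\qquad a:=\frac1{1-m}+\beta\gamma .
\end{equation}
Take $\tilde u=U$ in Step 1. By \eqref{slide}, the only possible $\lambda_*$ is $1$, so $(0,1]\subset\Lambda$. Thus for $\lambda<1$ the level $\sigma_\lambda(r)$ defined by $\lambda^\gamma\cQ(\lambda r,\sigma_\lambda)=\cQ(r,1)$ is nonincreasing in $r$. Differentiating at $\lambda=1$, we find that $(\gamma-N)/(a-\beta N)$ is nonincreasing in $r$. This is a decreasing function of $N$, since $a-\beta\gamma>0$. The limits of $N$ follow from \eqref{zeta}. \qed

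The mass of a self-similar solution is a power of $S$. Lemma \ref{cpt}(b) therefore shows that $r^{\nu p}F$ has a positive limit at infinity.

\begin{thm}[Convergence]\label{conv}
Suppose that $\cU_m\ne\emptyset$, and let $U\in\cU_m$ with $U(0,1)=1$. Then parts {\rm(i)} and {\rm(ii)} of Theorem $\ref{main}$ hold, and $\cU_m=\{U_\lambda:\lambda>0\}$.
\end{thm}
\pf Let $u$ be as in Theorem \ref{main}(i).

\step1{Two-sided bounds up to extinction}
By Lemmas \ref{tail} and \ref{entry} at a time $t_0\in(0,T)$, and Theorem \ref{sturm}, there are $\lambda_\pm$ with
\[
u(t)\succ U_{\lambda_-},\qquad u(t)\prec U_{\lambda_+}\qquad\mbox{for }t_0\le t<T.
\]
The level of $u$ with respect to $U_{\lambda_-}$ is nonincreasing in $z$, and that with respect to $U_{\lambda_+}$ is nondecreasing. Both are comparable to the level $\sigma$ with respect to $U$, because $U_{\lambda_\pm}\approx U$ and $S\cQ_S\approx\cQ$. Hence $\sigma(z,t)\approx\sigma(0,t)$, and so $P(t)\approx\Pi(\cdot,\sigma(0,t))$. Lemma \ref{shape} gives $\sigma(0,t)\approx T-t$ and
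\begin{equation}\label{ghpu}
u(x,t)\approx U(x,T-t)\qquad\mbox{for all $x$, and $t$ near }T .
\end{equation}

\step2{Identification of the limit}
Let $\lambda_\infty$ be the supremum of those $\lambda$ for which $\Theta[u(t),U_\lambda]>1$ on $[0,\infty)$ at some time $t<T$. It is finite, by Theorem \ref{sturm}, \eqref{ghpu} and Lemma \ref{entry}.

The rescaling $u_k(x,t)=k^{-\alpha}u(k^{-\beta}x,T+kt)$ leaves each $U_\lambda$ invariant. By \eqref{ghpu}, every sequence $k_n\to0$ has a subsequence with $u_{k_n}\to\tilde u\in\cU$. By Theorem \ref{sturm}, $\tilde u(t)\succ U_{\lambda_\infty}$ for all $t$. If $\tilde u\ne U_{\lambda_\infty}$, apply Proposition \ref{strict} with $U_n=U_{\lambda_\infty+1/n}$. This contradicts the definition of $\lambda_\infty$.

So $u_k\to U_{\lambda_\infty}$ as $k\to0$. By parts (a) and (b) of Lemma \ref{cpt}, $u_k(\cdot,-1)/U_{\lambda_\infty}(\cdot,1)\to1$ uniformly in $\RR^d$. This is (i).

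\step3{Uniqueness}
Apply (i) to a solution as in (ii). The value at $x=0$ gives $\alpha'=\alpha$. Then $F_1(y)/U_\lambda(S^{\beta-\beta'}y,1)\to1$ uniformly as $S\to0$. This forces $\beta'=\beta$ and $F_1=U_\lambda(\cdot,1)$. The last assertion follows from Theorem \ref{anc}. \qed

\section{Existence of the profile}\label{s6}

It remains to prove that $\cU_m$ is never empty. The main danger is that the profile could stay close to the singular solution $cS^{1/(1-m)}r^{-2s/(1-m)}$ over a longer and longer range of scales.

\begin{prop}[Uniform bounds]\label{apriori}
Let $K\subset(0,m_c)$ be compact. For $m\in K$, the constants in \eqref{ghp} can be chosen to depend only on $K,s,d$, for all $U\in\cU_m$.
\end{prop}
\pf All constants below are uniform in this sense. Write $F,V,P,Q$ for $U,V,\Pi,\cQ$ at $S=1$.

\step1{Bounds at each scale}
By \eqref{profile}, $a-\beta N>0$ for $0\le N<\nu$, so $|\beta|\le C$. Since $U_S\ge0$,
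\[
P\le V\le\Pi(\cdot,2)=2^aP(2^\beta\cdot).
\]
As $P\approx Q$ and $0\le N\le\nu$, we obtain $F\approx Q^p$ and $Q\approx I(Q^p)$. In particular $Q\ge cr^{2s}Q^p$, that is, $w:=r^\gamma Q\le C$.

We may then apply Proposition \ref{reg} at each radius $r$, on balls of radius $r/2$ and time intervals of length $cr^{2s}Q^{p-1}\le1/2$. It gives $|(r\partial_r)^jF|\le C_jF$. By \eqref{fact}, the same bounds hold for $Q$.

\step2{Comparison with tangent powers}
For $0<\theta<\nu$, the function $\cB r^{-\theta}$ is a positive multiple of $r^{-\theta-2s}$. Define $G(\theta)>0$ by
\[
\cA\big((\cB r^{-\theta})^m\big)=G(\theta)\,r^{-(\theta+2s)m}.
\]
It depends smoothly on $\theta$ and $m$.

Let $N(r_\theta)=\theta$ and $Q_*=Q(r_\theta)(r/r_\theta)^{-\theta}$. By Theorem \ref{anc}, $Q/Q_*$ is nondecreasing before $r_\theta$ and nonincreasing after it. So $q=Q-Q_*=-Q_*(1-Q/Q_*)$ is nonpositive, and nondecreasing before $r_\theta$. Lemma \ref{sign}(ii), with $b$ as in \eqref{b} for the pair $F,\cB Q_*$, gives $\cA V\ge\cA((\cB Q_*)^m)$ at $r_\theta$. By \eqref{profile},
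\begin{equation}\label{tangent}
\frac1{1-m}+\beta(\gamma-\theta)\ge G(\theta)\,w(r_\theta)^{m-1}.
\end{equation}

Let $w_*^{1-m}=(1-m)G(\gamma)$ and $\phi(\xi)=\log(w(e^\xi)/w_*)$. Then $\phi'=\gamma-N$, so $\phi$ is concave. By Step 1, $\phi\le C$ and $|\phi'''|\le C$. For small $\kappa>0$ let $[\xi_-,\xi_+]$ be the interval where $|\phi'|\le\kappa$. Multiplying the inequalities \eqref{tangent} for $\theta=\gamma\pm\kappa$ gives
\begin{equation}\label{sum}
\phi(\xi_-)+\phi(\xi_+)\ge-C\kappa^2 .
\end{equation}
In particular $|\phi|\le C$ on $[\xi_-,\xi_+]$.

\step3{The interval has bounded length}
Suppose $\xi_+-\xi_-\ge1$. By interpolation, $|\phi''|\le C\sqrt\kappa$ on the interval. Hence $\phi(\xi_\pm)\le\max\phi-c\kappa^{3/2}$. We fix $\kappa$ so small that this and \eqref{sum} imply $\max\phi\ge c_\kappa>0$.

Now suppose that $\xi_+-\xi_-\to\infty$ along a sequence of profiles, with $m$ and $\beta$ converging. By concavity and boundedness, $\phi=\max\phi+o(1)$ on intervals whose length tends to infinity. Dilate so that these intervals are centred at $\xi=0$. Along a subsequence, $w$ converges in $C^2_{\rm loc}(0,\infty)$ to a constant $\bar w\ge w_*e^{c_\kappa}$.

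The bounds $Q\le Cr^{-\gamma}$ and $F\le Cr^{-\gamma-2s}$ allow us to pass to the limit in $F=\cB Q$ and in \eqref{profile}. We get $G(\gamma)\bar w^m=\bar w/(1-m)$, that is, $\bar w=w_*$. This is a contradiction.

\step4{The tails}
Dilate so that $\phi$ is maximal at $0$. By Step 3, $Q(1)\approx1$ and $Q\le C\min(r^{-\gamma+\kappa},r^{-\gamma-\kappa})$. Since $\gamma p-2s=\gamma$, inserting this in $Q\approx I(Q^p)$ multiplies $\kappa$ by any factor smaller than $p$. This can be repeated on each side until the bounds $r^0$ at the origin and $r^{-\nu}$ at infinity are reached.

After a bounded number of steps, $Q\le C\jb r^{-\nu}$. The reverse bound follows from $Q(1)\approx1$ and $0\le N\le\nu$. Thus $F\approx\jb r^{-\nu p}$. \qed

\begin{thm}[Existence]\label{exist}
$\cU_m\ne\emptyset$ for every $0<m<m_c$.
\end{thm}
\pf Let $\mathcal E$ be the set of $m$ with $\cU_m\neq\emptyset$. It contains $m_s$, for which $cS^{1/(1-m)}\jb x^{-d-2s}$ is a solution. It is closed in $(0,m_c)$, by Proposition \ref{apriori} and Lemma \ref{cpt}. We prove that it is open.

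Let $U\in\cU_m$ and $m_n\to m$. Let $u_n$ be the solution with exponent $m_n$ and datum $U(\cdot,1)$, and let $T_n$ be its extinction time. We measure the distance of a potential from the known shape by
\[
\mathcal D(P)=\inf_{A,\lambda>0}\ \sup_x\left|\log\frac{P(x)}{A\,\Pi(\lambda x,1)}\right| .
\]
This is scale invariant. By Lemma \ref{tail}, $\mathcal D(P_n(t))$ is continuous in $t\in(0,T_n)$.

\step1{Times away from extinction}
By \eqref{mp}, $P_n(t)\to\Pi(\cdot,1-t)$ uniformly on $\RR^d\times[0,1]$. Also $P_n\le C\jb x^{-\nu}$. Therefore $\sup r^{\gamma_n}P_n(1)\to0$, where $\gamma_n$ corresponds to $m_n$, and Lemma \ref{shape}(a) gives $T_n\to1$.

By \eqref{bc}, as in Lemma \ref{tail}, $u_n\approx\jb x^{-\nu/m_n}$ uniformly on compact subintervals of $(0,1)$. Lemma \ref{cpt} then shows that $\mathcal D(P_n(t))\to0$ uniformly on such subintervals.

\step2{Times near extinction}
Suppose that for infinitely many $n$ there is a first time $t_n\in[1/4,T_n)$ with $\mathcal D(P_n(t_n))=1$. By Step 1, $T_n-t_n\to0$. Lemma \ref{shape}(b) applies on $[T_n/2,t_n]$, with uniform constants.

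Move $T_n$ to $0$, and rescale by \eqref{scal} so that $t_n$ becomes $-1$ and the length scale at that time becomes $1$. A subsequence converges to a solution $\tilde u$ with exponent $m$ on $(-\infty,-1]$. It satisfies \eqref{ghp} for $S\ge1$, and $\mathcal D(\tilde P(-1))=1$.

Continue $\tilde u$ up to its extinction time. By Lemma \ref{tail} and \eqref{ghpu}, a time translate of $\tilde u$ belongs to $\cU_m$. By Theorem \ref{conv}, this translate is one of the $U_\lambda$. So $\mathcal D(\tilde P(-1))=0$, a contradiction.

\step3{Conclusion}
For large $n$ we thus have $\mathcal D(P_n(t))<1$ on $[1/4,T_n)$, and Lemma \ref{shape}(b) applies up to $T_n$. Fix such an $n$ and rescale $u_n$ at times tending to $T_n$. Lemma \ref{cpt} produces an element of $\cU_{m_n}$. \qed

\noindent{\sl Proof of Theorem $\ref{main}$.~}
Parts (i) and (ii) follow from Theorems \ref{anc}, \ref{conv} and \ref{exist}. Proposition \ref{apriori}, Lemma \ref{cpt} and uniqueness show that the normalized solution $U$ depends continuously on $m$. Since $U(0,2)=2^\alpha$, so do $\alpha$ and $\beta$.

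The mass $M_U(S)=S^{\alpha-d\beta}M_U(1)$ is strictly increasing, which gives the upper bound for $\beta$. By \eqref{h}, $|\cQ_z(0,S)|=S^{a+2\beta}|\cQ_z(0,1)|$ is nondecreasing. So $a+2\beta\ge0$, which is the lower bound.

For the sign we use a Pohozaev identity. Let $P=IF$, $(f,g)=\int fLg$, and $Z=x\cdot\nabla P+\frac\nu2P\not\equiv0$. The homogeneity of the Riesz kernel gives $(Z,P)=0$. Self-similarity gives $F^m=(a-\beta\nu/2)P+\beta Z$. Also $LZ=x\cdot\nabla F+\frac{d+2s}2F$. Therefore
\[
\beta\,(Z,Z)=\int F^mLZ=\Big(\frac{d+2s}2-\frac d{1+m}\Big)\int F^{1+m},
\]
and the factor in parentheses has the sign of $m-m_s$. \qed

\noindent{\bf Open Problems.} It would be interesting to know which solutions in the focusing range have the profile $F$ without being radially nonincreasing, and to find the rate of convergence in Theorem \ref{main}(i).

\section{Appendix. Complements and computations}

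\subsection{Proof of the factorization}

For $0<\theta<\nu$ we have the classical formula
\begin{equation}\label{power}
Lr^{-\theta}=4^s\,\frac{\Gamma(s+\frac\theta2)\,\Gamma(\frac{d-\theta}2)}{\Gamma(\frac\theta2)\,\Gamma(\frac{\nu-\theta}2)}\;r^{-\theta-2s},
\end{equation}
and a Beta integral gives $\cA r^{-\theta}=c\,\Gamma(\frac{d-\theta}2)\,\Gamma(\frac{\nu-\theta}2+1)^{-1}r^{-\theta}$. For $u=r^{-\theta-2s}$, both $\cA Iu$ and $\cJ\bar u$ are therefore multiples of
\[
\frac{\Gamma(\theta/2)}{(\nu-\theta)\,\Gamma(s+\theta/2)}\;r^{-\theta},
\]
with positive factors that do not depend on $\theta$.

Both operators are $r^{2s}$ times a multiplicative convolution with a positive kernel. By uniqueness of the Mellin transform they are proportional, which is the first identity in \eqref{fact}. The second is Marchaud's inversion formula $D\cJ=c\,{\rm Id}$, $c>0$, see \cite{SKM}. The third follows from $z\partial_z\cJ f=\cJ(zf_z+sf)$.

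\subsection{Interior regularity}

We quote two estimates for classical solutions of $w_t+b(x,t)Lw=f$ in a cylinder, with $b$ between two positive constants. Here $C^\epsilon$ denotes the parabolic H\"older class.
\begin{itemize}
\item[(H)] For some $\epsilon>0$, the interior $C^\epsilon$ norm of $w$ is bounded in terms of $\|f\|_\infty$ and the supremum of $|w|$ over all $x\in\RR^d$ \cite[Theorem 1.1]{SS}.
\item[(S)] For small $\epsilon$, if $b,f\in C^\epsilon$ and $w\in C^\epsilon$ globally in $x$, the interior $C^{1+\epsilon/2s,\,2s+\epsilon}_{t,x}$ norm of $w$ is bounded in terms of these norms \cite[Theorem 1.1]{DZ}.
\end{itemize}

\begin{prop}\label{reg}
Let $u$ be a bounded solution for $-1\le t\le0$, not necessarily radial. Assume $K^{-1}\le u\le K$ in $B_1\times[-1,0]$, and $\int u^m\jb x^{-d-2s}dx\le K$ for all $t$. Then each spatial derivative of $u$ is H\"older continuous in $B_{1/2}\times[-1/2,0]$. The bounds depend only on the order, on $K,s,d$, and, locally uniformly, on $m$.
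\end{prop}
\pf We shrink the cylinder slightly at each step. The function $v$ solves $v_t+mu^{m-1}Lv=0$. After a spatial cut-off, (H) gives $u\in C^\epsilon$. Put
\[
W=I\big(\chi_{B_1}u(-1)\big)-\int_{-1}^tv .
\]
Then $LW=u$ and $W_t=-(LW)^m$ in $B_1$. Also $W$ is bounded and Lipschitz in $t$ with values in $L^1(\jb x^{-d-2s}dx)$.

Spatial increments of $W$ solve the linear equation, with a $C^\epsilon$ coefficient of the form \eqref{b}. When they are cut off, the far part contributes a right-hand side in which the increment can be moved onto the smooth kernel. For difference quotients of order at most one, this term is bounded in $C^\epsilon$.

Applying (H) to quotients of orders $\epsilon,2\epsilon,\dots,1$ gives $\nabla W\in C^\epsilon$. Then (S) gives $\nabla v=-\nabla W_t\in C^\epsilon$. A spatial derivative of $W$ of order $j$ solves the same linear equation, with a right-hand side that involves only derivatives of $u$ of order less than $j$. So the argument can be repeated by induction on $j$. \qed

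\end{document}
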